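\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\T{\mathsf{T}}
\def\K{\mathsf{K}}
\def\X{\mathsf{X}}
\def\Ch{\mathsf{O}}
\def\Sym{\mathfrak{S}}
\def\eps{\varepsilon}
\def\supp{\operatorname{supp}}
\def\sgn{\operatorname{sgn}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Wait-free renaming with fewer than $2n-2$ names}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $n$ asynchronous processes, any of which may crash, have to choose distinct names by reading and writing a shared memory. It has been known since 1990 that $2n-1$ names are enough, and Casta\~neda and Rajsbaum proved that one name can be spared exactly when $n$ is not a prime power. We determine when a second name can be spared: this happens if and only if none of $n$, $n-1$, $n-2$, $n-3$ is a prime power and $n$ is not the sum of two distinct powers of one prime. The first such $n$ is $57$. We also prove that at least $2n-\log_2(n+1)$ names are always needed, where the previous general bound was $2n-O(n^{0.525})$. Our main tool is the signed count behind the Sperner lemma with symmetric boundary of Meunier and Zerbib, which we carry out around a single vertex and on several blocks of processes at once.
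\end{abstract}

\maketitle

\section{Introduction}

In the {\em renaming problem}, $n\geq 2$ processes start with distinct identifiers from a large ordered set and have to end with distinct {\em names} from a small set $C$. They communicate through shared read/write registers, they run at arbitrary speeds, and any number of them may crash. A protocol is {\em wait-free} if every process that does not crash chooses its name after finitely many steps. As usual, all processes run the same program, which uses the identifiers only by comparing them. We denote by $M(n)$ the smallest size of $C$ for which there is a wait-free protocol.

The problem was introduced by Attiya, Bar-Noy, Dolev, Peleg, and Reischuk~\cite{ABDPR}, to whom the bound $M(n)\leq 2n-1$ goes back. After the work of Herlihy and Shavit~\cite{HS}, this bound was believed to be always tight. Casta\~neda and Rajsbaum~\cite{CR1,CR2} then found that $M(n)=2n-1$ when $n$ is a prime power, while $M(n)\leq 2n-2$ otherwise. This left open for which $n$ their protocol is optimal. Our main result gives the complete answer.

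\begin{theorem}\label{main}
Wait-free renaming of $n$ processes with $2n-3$ names is possible if and only if the following two conditions hold:
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{i} None of $n$, $n-1$, $n-2$, $n-3$ is a prime power.
\item\label{ii} The number $n$ is not of the form $p^k+p^\ell$ with $p$ prime and $k>\ell\geq 0$.
\end{enumerate}
\end{theorem}

These conditions hold for almost all $n$, so one may ask how many names can be spared altogether. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$.

\begin{theorem}\label{log}
We have $M(n)\geq 2n-\alpha(n)\geq 2n-\log_2(n+1)$ for every $n$.
\end{theorem}

Thus $M(n)$ is now known up to an additive logarithmic term. We have not determined its exact value for all $n$.

The closest earlier work is by Attiya, Casta\~neda, Herlihy, and Paz~\cite{ACHP}, who proved that $2n-2$ names are needed when $n-1$ is a prime power. Their argument gives $M(n)\geq n+q-1$, where $q$ is the largest prime power not exceeding $n$. With the bound of~\cite{BHP} on prime gaps, this is $2n-O(n^{0.525})$. We know of no better lower bound in the literature.

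\begin{example}
The smallest case not covered by these results was $n=15$. Since $13$ is prime, Theorem~\ref{main} gives $M(15)=28$. The smallest number satisfying~\ref{i} is $36=2^5+2^2$, which violates~\ref{ii}. The next one is $57$, which satisfies both conditions. Hence $M(n)=2n-2$ for every $n\leq 56$ that is not a prime power. We shall see that $M(57)=111$.
\end{example}

Our starting point is the work of Meunier and Zerbib~\cite{MZ} on envy-free cake division. They replace the boundary condition of Sperner's lemma by the requirement that all facets of the simplex look alike, and they sum determinants over the triangulation. Symmetric parts contribute equally, so their total vanishes modulo a prime. A renaming protocol is a triangulation with exactly this symmetry, and a count of the same kind underlies the prime power case~\cite{CR1,AP}. We use it in two further ways. Applied to several blocks of processes at once, it gives Theorem~\ref{log} and the necessity of~\ref{ii}. Applied to the simplices around one vertex, it gives the necessity of~\ref{i}. This is done in Section~\ref{sec:sperner}.

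In Section~\ref{sec:constr} we go in the opposite direction. We write down the linear relations that these signed counts have to satisfy, solve them one prime at a time, and turn the solution into a triangulation. Combining different primes in order to cancel a single integer is the method of~\cite{CR2}, and of Avvakumov and Karasev~\cite{AK} for cakes. Here there is also an obstruction at every vertex.

\subsection*{Algorithmic aspects}
The linear part of our construction is effective. The topological part relies on the Hurewicz theorem and on simplicial approximation, and it gives no useful bound on the running time of the protocol. For $2n-2$ names, a polynomial bound is proved in~\cite{ACHP}. We do not know whether there is one for $2n-3$ names.

\subsection*{Protocols and triangulations}
Let $\Delta$ be the standard simplex in $\R^n$. For $F\subseteq[n]$, let $\Delta^F$ be the face spanned by the unit vectors with indices in $F$. Let $\supp(x)$ be the set of indices of the nonzero coordinates of $x$. A {\em naming} consists of a triangulation $\T$ of $\Delta$ and, for each vertex $x$, an {\em owner} $o(x)\in\supp(x)$ and a name $\lambda(x)\in C$, such that adjacent vertices have distinct owners. It is {\em proper} if adjacent vertices also have distinct names.

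Borrowing the word from~\cite{MZ}, we call a naming {\em nice} if the following holds for every increasing bijection $r\colon F\to F'$ between subsets of $[n]$: the induced linear map $\Delta^F\to\Delta^{F'}$, also denoted by $r$, is an isomorphism of triangulations with $o\circ r=r\circ o$ and $\lambda\circ r=\lambda$.

We need only one fact from distributed computing. {\em There is a wait-free renaming protocol with names in $C$ if and only if there is a proper nice naming with names in $C$.} This is the computability theorem of Herlihy and Shavit~\cite{HS}, in the form for comparison-based protocols used in~\cite{CR1,CR2}; see also~\cite[Chapter 12]{HKR}.

\section{Sperner-type results for nice namings}\label{sec:sperner}

\subsection{Statements}
Both results of this section say that a nice naming with too few names has an edge whose endpoints have the same name.

\begin{proposition}\label{prop:log}
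If $|C|<2n-\alpha(n)$, then no nice naming is proper.
\end{proposition}

\begin{proposition}\label{prop:nec}
If $|C|=2n-3$ and $n$ violates~\ref{i} or~\ref{ii}, then no nice naming is proper.
\end{proposition}

\subsection{Preliminaries}
Fix a nice naming. A full-dimensional simplex $\tau$ of $\T$ in a face $\Delta^F$ has one vertex of each owner $i\in F$. Let $w_i$ be the name of this vertex. Let $\sgn(\tau)$ be the sign of the determinant whose columns are the vertices of $\tau$, seen in $\R^F$ and sorted by owner. If $\sigma$ is empty or a vertex, and $\varphi$ is a function of $(w_i)_{i\in F}$, we put
$$\av{\varphi}^F_\sigma=\sum_{\tau\supseteq\sigma}\sgn(\tau)\,\varphi\big((w_i)_{i\in F}\big),$$
the sum being over the full-dimensional simplices in $\Delta^F$. It is zero if $\sigma$ does not lie in $\Delta^F$. We omit $F$ when $F=[n]$, and $\sigma$ when it is empty.

\begin{lemma}\label{lem:face}
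Suppose that $|F|\geq2$, that $i\in F$ is not the owner of $\sigma$, and that $\varphi$ does not depend on $w_i$. Then $\av{\varphi}^F_\sigma=\av{\varphi}^{F\setminus\{i\}}_\sigma$. In particular, $\av{1}=1$.
\end{lemma}

\begin{proof}
Group the simplices $\tau$ according to their facet $\rho$ opposite the vertex of owner $i$. If $\rho$ is not in the boundary of $\Delta^F$, it belongs to two simplices of opposite signs, and their terms cancel. Otherwise $\rho$ lies in a facet of $\Delta^F$, and its owners force this facet to be $\Delta^{F\setminus\{i\}}$. Then $\rho$ belongs to one $\tau$, and expansion along row $i$ gives $\sgn(\tau)=\sgn(\rho)$.
\end{proof}

For $B\subseteq[n]$ and $Z\subseteq C$, let $\eps_B(Z)$ be the function that equals $1$ if $w_i\in Z$ for all $i\in B$, and $0$ otherwise. Write $\overline Z=C\setminus Z$.

\begin{lemma}\label{lem:block}
Let $B$ be an interval of $[n]$ that is disjoint from $\supp(\sigma)$ and whose size is a power of the prime $p$. If $\varphi$ does not depend on the $w_i$ with $i\in B$, then
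$$\av{\varphi\,\eps_B(Z)}_\sigma+\av{\varphi\,\eps_B(\overline Z)}_\sigma\equiv\av{\varphi}_\sigma\pmod p.$$
\end{lemma}

\begin{proof}
We have $\eps_B(\overline Z)=\sum_{I\subseteq B}(-1)^{|I|}\eps_I(Z)$. By Lemma~\ref{lem:face}, for nonempty $I$ the number $\av{\varphi\,\eps_I(Z)}_\sigma$ can be computed in the face $([n]\setminus B)\cup I$. The increasing bijection between two such faces of the same size is the identity outside $B$. By niceness, the number depends only on $|I|$. Finally, $p$ divides $\binom{|B|}{j}$ for $0<j<|B|$, and $(-1)^{|B|}\equiv-1$.
\end{proof}

\subsection{Proofs}
In both proofs we suppose for a contradiction that a proper nice naming is given.

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Let $s=\alpha(n)$. By adding unused names, we may assume that $|C|=2n-s-1$. Split $[n]$ into intervals $B_1,\ldots,B_s$ whose sizes are powers of $2$, and write $\eps_i$ for $\eps_{B_i}$. We compute modulo $2$.

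Let $\K$ be the order complex of the subsets $Z$ of $C$ with $n-s\leq|Z|\leq n-1$. It is $(s-2)$-connected, since rank-selected subposets of a Boolean lattice are shellable~\cite{Bj}. Complementation is a simplicial involution $\nu$ of $\K$. We use ordered chains, that is, linear combinations of tuples of pairwise comparable sets. Starting from a vertex $h_0$, connectivity provides $j$-chains $h_j$ with
$$\partial h_{j}=h_{j-1}+\nu h_{j-1}\qquad(1\leq j\leq s-1).$$
They play the role of the hemispheres in the proof of Ky Fan's lemma~\cite{Fan}. For $0\leq j\leq s-1$, define two cochains by
\begin{align*}
\Phi_j(Z_0,\ldots,Z_j)&=\Big\langle\prod_{i=1}^j\big(\eps_i(Z_{i-1})+\eps_i(Z_i)\big)\Big\rangle,\\
\Psi_j(Z_0,\ldots,Z_j)&=\Big\langle\eps_{j+1}(Z_j)\prod_{i=1}^j\big(\eps_i(Z_{i-1})+\eps_i(Z_i)\big)\Big\rangle.
\end{align*}
The expression inside $\Psi_j$ is the cup product $\delta\eps_1\smile\cdots\smile\delta\eps_j\smile\eps_{j+1}$, so $\delta\Psi_j=\Phi_{j+1}$ for $j\leq s-2$. Lemma~\ref{lem:block}, applied to one block after another, gives $\Psi_j+\Psi_j\circ\nu=\Phi_j$. Therefore
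$$\Phi_{j+1}(h_{j+1})=\Psi_j(h_j+\nu h_j)=\Phi_j(h_j),$$
and $\Phi_{s-1}(h_{s-1})=\Phi_0(h_0)=\av1=1$.

On the other hand, a simplex can contribute to $\Psi_{s-1}(Z_0,\ldots,Z_{s-1})$ only if all its $n$ names lie in the largest $Z_i$, which has at most $n-1$ elements. Hence $\Psi_{s-1}=0$, and so $\Phi_{s-1}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nec}]
If $n$ is a prime power, Lemma~\ref{lem:block} with $B=[n]$, $\varphi=1$, and $|Z|=n-1$ gives $0\equiv1$. We may thus assume that $n\geq6$. Three cases remain, the first of which includes the case where $n-1$ is a prime power. Congruences are modulo $p$.

\smallskip\noindent{\em Case 1: $n=a+b$, where $a>b\geq1$ are powers of $p$.}
Split $[n]$ into intervals $B_1$ and $B_2$ of sizes $a$ and $b$, and write $\eps_i$ for $\eps_{B_i}$. Let $Z\subset Z'$ have sizes $n-2$ and $n-1$, and let $\varphi=\eps_2(Z')-\eps_2(Z)$. Since $Z'$ and $\overline Z$ have fewer than $n$ elements,
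$$\av{\eps_1(Z)\,\varphi}=0\qquad\mbox{and}\qquad\big\langle\eps_1(\overline Z)\big(\eps_2(\overline{Z})-\eps_2(\overline{Z'})\big)\big\rangle=0.$$
By Lemma~\ref{lem:block} for $B_2$, the second equality gives $\av{\eps_1(\overline Z)\,\varphi}\equiv0$. The same lemma for $B_1$ then gives $\av\varphi\equiv0$. So $\av{\eps_2(Z)}$ has the same residue $\gamma$ for all $Z$ of size $n-2$ or $n-1$. Taking complements gives $2\gamma\equiv1$.

Now fix $Z_0\subseteq C$ of size $n-1+b$ and sum over its subsets of size $n-1$:
$$\binom{a+2b-1}{b}\gamma\equiv\binom{a+b-1}{b}\av{\eps_2(Z_0)}.$$
By Lucas' theorem, the two binomial coefficients are congruent to $1$ and $0$. Thus $\gamma\equiv0$, a contradiction.

\smallskip\noindent{\em Case 2: $n-2$ is a power of $p$.}
Let $B=\{3,\ldots,n\}$. Let $x$ be a vertex of $\T$ in the interior of the edge $\Delta^{\{1,2\}}$, and let $I=\{1,2\}\setminus\{o(x)\}$. Take $A\subseteq C\setminus\{\lambda(x)\}$ of size $n-2$. In a simplex containing $x$, the other $n-1$ names can lie neither all in $A$ nor all in $\overline A$. Hence
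$$\av{\eps_I(A)\eps_B(A)}_x=\av{\eps_I(\overline A)\eps_B(\overline A)}_x=0.$$
By Lemma~\ref{lem:face}, the functional $\av\cdot_x$ vanishes on every function that is independent of some $w_i$ with $i\in I$. We may therefore replace $\eps_I(\overline A)$ by $(-1)^{|I|}\eps_I(A)$, and Lemma~\ref{lem:block} gives
\begin{equation}\label{eq:local}
\av{\eps_I(A)}_x\equiv0.
\end{equation}
Computed in $\Delta^{\{1,2\}}$, this says that $A$ contains both or neither of the names of the two neighbors of $x$ on that edge. As $A$ is arbitrary, these names are equal. The names along the edge thus alternate, like the owners, and its two ends have different names. This contradicts niceness.

\smallskip\noindent{\em Case 3: $n-3$ is a power of $p$.}
For each ordering $\omega$ of three {\em colors} $1,2,3$, take a copy of the triangulated face $\Delta^{\{1,2,3\}}$ in which the vertices of owner $i$ have color $\omega(i)$. Each side of the copy corresponds to an ordered pair of colors, and each corner to a color. Identify the sides with the same pair and the corners with the same color. By niceness, we get a complex $\X$ made of triangles, whose vertices have colors and names. It subdivides the complex of injective words on three letters, which is simply connected~\cite{Far}. The group $\Z/3$ acts freely on $\X$ by rotating the colors.

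\begin{claim}
Let $x$ be a vertex of $\X$ and let $I$ consist of the two other colors. Let $z$ be an integer function on the triangles at $x$ whose sum over the triangles containing any given edge at $x$ is zero. Then $\sum_\tau z(\tau)\eps_I(A)(\tau)\equiv0$ for every $A\subseteq C\setminus\{\lambda(x)\}$ of size $n-2$.
\end{claim}

\begin{proof}
In each copy $\omega$ containing $x$, we have $z=z_\omega\sgn$ for some integer $z_\omega$. For each side containing $x$, the $z_\omega$ of the three copies with this side sum to zero. Consider functions of the names $w_4,\ldots,w_n$ and of the names of the colors in $I$. The ordering $\omega$ matches the colors with the owners $1,2,3$, and so defines a functional $\av\cdot_{x,\omega}$ on these functions.

If $\varphi$ is independent of the name of a color $i\in I$, then by Lemma~\ref{lem:face} and niceness $\av\varphi_{x,\omega}$ depends only on the side obtained by deleting $i$ from $\omega$. It is zero if $x$ is not on that side. Hence $\sum_\omega z_\omega\av\cdot_{x,\omega}$ vanishes on $\varphi$. The proof of~\eqref{eq:local} now applies to this functional, with $B=\{4,\ldots,n\}$.
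\end{proof}

For three disjoint ordered pairs $(d_k,d'_k)$ of names, let $u_k=1_{d_k}-1_{d'_k}$. For a color $j$ and distinct names $w=(w_1,w_2,w_3)$, indexed by the colors, consider the number
$$\sum_{\pi(j)=1}\ \prod_{i=1}^3u_{\pi(i)}(w_i)-\sum_{\pi(j)=2}\ \prod_{i=1}^3u_{\pi(i)}(w_i),$$
where $\pi$ runs over $\Sym_3$. Collect these numbers modulo $p$, for all choices of the pairs, into a vector $\varphi_j(w)$ in a finite $\F_p$-vector space $G$. These vectors have three properties.

First, $\varphi_1+\varphi_2+\varphi_3=0$.

Second, the alternating sum of $\varphi_j$ along any cycle in the link of a vertex $x$ of color $j$ is zero. Indeed, the terms with $\pi(j)=1$ add up to $u_1(\lambda(x))(u_2\otimes u_3+u_3\otimes u_2)$. If $u_1(\lambda(x))\neq0$, then the second factor is an alternating sum of four functions $\eps_I(A)$ as in the claim: let $A$ take one name from each of the second and third pairs, and keep the rest of $A$ fixed. The terms with $\pi(j)=2$ are treated in the same way.

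Third, the alternating sum of $\varphi_j$ over a {\em square} is nonzero. A square consists of the four triples in which $j$ has a name $c$ and the other two colors have names in $\{a,b\}$ and in $\{d,e\}$, these five names being distinct. To see this, take $(d_1,d_2,d_3)=(c,a,d)$ and three new names $d'_k$, which is possible as $|C|\geq9$. The corresponding coordinate of the sum is $\pm1$.

For a triangle of $\X$ with names $w$, let $e_i$ be its edge opposite color $i$. As $\X$ is simply connected, the first homology group of $\X$ minus its vertices is generated by cycles in the links. The first two properties thus provide a function $\psi$ from the edges of $\X$ to $G$, unique up to a constant, such that in every triangle
\begin{equation}\label{eq:psi}
\psi(e_{j+1})-\psi(e_{j+2})=\varphi_j(w)\qquad(j\in\Z/3).
\end{equation}
By uniqueness, rotating the colors adds to $\psi$ a constant $g$ with $3g=0$.

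We define a second complex $\X'$. Its vertices are the pairs (color, name). Two vertices with distinct colors and distinct names are joined by one edge for each {\em value} in $G$. A triangle is attached to each cycle of three edges whose values satisfy~\eqref{eq:psi}. Rotating the colors and adding $g$ to the values is a free action of $\Z/3$ on $\X'$, and $\psi$ defines an equivariant map $\X\to\X'$. It induces an injection of $\Z/3=\pi_1(\X/(\Z/3))$ into $\pi_1(\X'/(\Z/3))$.

The links of $\X'$ are simple bipartite graphs. A cycle of length four in one of them would project onto a square, which the third property forbids. So the links have girth at least six. With equilateral triangles, $\X'/(\Z/3)$ is then a compact space of nonpositive curvature, and its fundamental group is torsion-free~\cite[II.4.13, II.5.2, II.5.6]{BH}. This is a contradiction.
\end{proof}

\section{Nice namings with $2n-3$ names}\label{sec:constr}

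Throughout this section, $n\geq6$ and $|C|=2n-3$.

\subsection{Statements}
A {\em law of order $k$} on a set $N$ of names is an integer function $\mu$ on the words of length at most $k$ over $N$ that vanishes on words with a repeated letter and satisfies
\begin{equation}\label{eq:law}
\sum_{a\in N}\mu(uav)=\mu(uv)\qquad\mbox{whenever }|uv|<k.
\end{equation}
Its {\em mass} is its value on the empty word. A law on a subset of $N$ is regarded as a law on $N$. By Lemma~\ref{lem:face}, the signed counts of simplices in a proper nice naming form a law of order $n$ and mass $1$. (Integer tensors whose projections agree in this way are called crystals by Ciardo and \v Zivn\'y~\cite{CZ}.)

The counts around a vertex are described by the next notion. Fix a name $c$ and integers $1\leq j\leq t$. Consider the words over $C$ of length at most $n$ in which $t$ positions are marked, the $j$th of them, called the {\em pivot}, carrying the letter $c$. A {\em local law of type $(t,j,c)$} is an integer function on these words such that
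\begin{itemize}
\item it vanishes on words with a repeated letter,
\item summing over the letter in an unmarked position deletes this position, as in~\eqref{eq:law},
\item summing over the letter in a marked position other than the pivot gives zero.
\end{itemize}
Its {\em base} is its restriction to the words of length $t$. A local law of type $(1,1,c)$ is a {\em pointed law at $c$}, and its {\em mass} is its value on the word $c$. For instance, the restriction $\mu_c$ of a law $\mu$ of order $n$ to the words containing $c$ is a pointed law.

Summing a local law over all choices of the marked positions other than the pivot gives a pointed law, its {\em shadow}. A pointed law at $c$ is {\em removable} if it is the sum of the shadows of two local laws of types $(2,1,c)$ and $(2,2,c)$. Its mass is then zero. Fix a name $c_0$. A law $\mu$ of order $n$ on $C$ is {\em anchored} if $\mu_c$ is removable for every $c\neq c_0$.

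\begin{proposition}\label{prop:law}
If $n$ satisfies~\ref{i} and~\ref{ii}, then there is an anchored law of mass $1$.
\end{proposition}

\begin{proposition}\label{prop:real}
If there is an anchored law of mass $1$, and if neither $n-2$ nor $n-3$ is a prime power, then there is a proper nice naming with names in $C$.
\end{proposition}

\subsection{Preliminaries}
We use standard homotopy theory as in~\cite[Chapter 4]{Hat}. The {\em chessboard complex} $\Ch(F,N)$ has vertex set $F\times N$, and its simplices are the partial injections from $F$ to $N$. By~\cite{BLVZ}, it is $(\kappa-2)$-connected for
\begin{equation}\label{eq:conn}
\kappa=\min\big\{|F|,\,|N|,\,\lfloor(|F|+|N|+1)/3\rfloor\big\}.
\end{equation}

A {\em measure} on $F$ is an integer function on the injections from $F$ to $N$. Summing over the name of $i$ gives its {\em marginal} on $F\setminus\{i\}$. A measure is {\em harmonic} if all these marginals vanish. A {\em rim} on $F$ is a family of measures $\theta_i$ on $F\setminus\{i\}$, for $i\in F$, such that $\theta_i$ and $\theta_j$ have the same marginal on $F\setminus\{i,j\}$. It is {\em fillable} if it is the family of marginals of a measure. Up to signs, the rims are the $(|F|-2)$-cycles of $\Ch(F,N)$, and the fillable ones are the boundaries.

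By~\eqref{eq:conn}, all rims are fillable when $|N|\geq2|F|-1$. In particular, when $|N|\geq 2k-1$ there is a law of order $k$ on $N$ with any prescribed values on the words of length one.

We need two products. Let $\mu_1,\ldots,\mu_s$ be laws of orders $k_1,\ldots,k_s$ on disjoint sets $N_i$, and let $k=\sum k_i$. For a word $w$ over $\bigcup N_i$, let $w^i$ be its subword over $N_i$. We put
$$(\mu_1\times\cdots\times\mu_s)(w)=\binom{k-|w|}{k_1-|w^1|,\ldots,k_s-|w^s|}\prod_{i=1}^s\mu_i(w^i),$$
which is understood to be zero if some $|w^i|$ exceeds $k_i$. By Pascal's rule, this is a law of order $k$. Suppose that the $\mu_i$ have mass $1$ and that the $k_i$ are the powers of $p$ in the base $p$ expansion of $k$, repeated according to the digits. Then the mass of the product is prime to $p$, by Lucas' theorem.

Next, let $z$ be a harmonic measure on $[t]$ with $t\geq1$, and let $\rho$ be a law of order $k$ on a disjoint set of names. Let $w'$ and $w''$ be the subwords of $w$ over the two sets of names. We put $(z*\rho)(w)=z(w')\rho(w'')$ if $|w'|=t$, and $(z*\rho)(w)=0$ otherwise. This is a law of order $t+k$ and mass $0$.

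\begin{lemma}\label{lem:base}
If $k\geq 2$ is not a prime power, there is a law of order $k$ and mass $1$ on $2k-2$ names. Consequently, if $t\in\{2,3\}$ and $n-t$ is not a prime power, then every harmonic measure on $[t]\setminus\{j\}$ with names in $C\setminus\{c\}$ is the base of a local law of type $(t,j,c)$. This local law can be chosen to depend additively on its base.
\end{lemma}

\begin{proof}
Products of two laws give the masses $\binom ki$ for $0<i<k$, whose greatest common divisor is $1$.

Call $1_d-1_{d'}$ a {\em pair}. Harmonic measures on one process are sums of pairs. Harmonic measures on two processes are the cycles of a complete bipartite graph minus a perfect matching. They are generated by the cycles of length four, because any three vertices on one side have a common neighbor. It is thus enough to treat a product $z$ of $t-1$ disjoint pairs. Take a law $\rho$ of order $n-t$ and mass $1$ on the remaining $2(n-t)-2$ names. The desired local law is the value of $z$ on the marked letters other than the pivot, times the value of $\rho$ on the unmarked subword. An additive choice exists because the harmonic measures form a free abelian group.
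\end{proof}

Write $\nu\approx\nu'$ if the pointed law $\nu-\nu'$ is removable. A law $\rho$ of order $n-1$ on $C\setminus\{c\}$ gives a pointed law $\rho^c$, defined by $\rho^c(ucv)=\rho(uv)$. Conversely, a pointed law $\nu$ gives two laws, $\nu_+(w)=\nu(cw)$ and $\nu_-(w)=\nu(wc)$.

\begin{lemma}\label{lem:rem}
Every pointed law satisfies $\nu\approx(\nu_+)^c\approx(\nu_-)^c$. Moreover, let $\rho=\rho_1\times\cdots\times\rho_s$ have order $n-1$, where $\rho_i$ is a law of order $k_i$ on $N_i\subseteq C\setminus\{c\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $|N_i|\geq2k_i-1$, then replacing $\rho_i$ by a law of the same order and mass on $N_i$ does not change the class of $\rho^c$.
\item Suppose that all $\rho_i$ have mass $1$, that $|N_i|\geq2k_i-1$ for all $i$, and that at least three $k_i$ are positive. Then the class of $\rho^c$ depends only on $c$ and on the $k_i$.
\end{enumerate}
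\end{lemma}

\begin{proof}
We indicate a marked letter by a dot. The formula
$$\eta(u\,\dot a\,v\,\dot c\,w)=\nu(uacvw)-\nu(ucavw)$$
defines a local law, whose shadow telescopes to $\nu-(\nu_+)^c$. The case of $\nu_-$ is symmetric.

For (a), let $\rho_i'$ be the new law. Filling rims by induction on the length, we find a function $\beta$ on the words $ucv$, with $uv$ over $N_i$ and $|uv|\leq k_i$, that obeys the rules of a pointed law and has $\beta_-=\rho_i$ and $\beta_+=\rho_i'$. Use $\beta$, with order $k_i+1$, as the $i$th factor in the product formula. This gives a pointed law $\nu$ for which $\nu_-$ and $\nu_+$ are the old and the new product.

For (b), we may assume by (a) that $|N_i|=\max\{2k_i-1,0\}$. At most $2n-5$ names are then used, so some name of $C\setminus\{c\}$ is free. By (a), we can exchange a free name with a name of any $N_i$. These exchanges connect all choices of the $N_i$.
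\end{proof}

The next two lemmas are needed only when $n$ is twice a prime power.

\begin{lemma}\label{lem:zero}
If $n-2$ is not a prime power and $\nu$ is a pointed law of mass $0$, then $(n-1)\nu$ is removable.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rem}, we may assume that $\nu=\rho^c$. Let $[d]$ be the law of order $1$ and mass $1$ on $\{d\}$. Put $\rho_{(d)}(w)=\rho(dw)$ and $\pi=\sum_{d\neq c}[d]\times\rho_{(d)}$. By the product formula,
$$\big((n-1)\rho-\pi\big)(w)=\sum_{j=1}^{|w|}\big(\rho(w)-\rho(w\mbox{ with its $j$th letter moved to the front})\big).$$
Move this letter one step at a time. The right-hand side becomes the sum, over all ways of marking one letter of $w$, of
$$\zeta(u\,\dot a\,v)=\sum_{v=v'dv''}\big(\rho(uadv'v'')-\rho(udav'v'')\big).$$
Each summand has sum zero over $a$, and also over $d$. Hence $\zeta$ gives local laws of types $(2,1,c)$ and $(2,2,c)$ when a pivot is inserted and ignored. It follows that $(n-1)\nu\approx\pi^c$.

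The second factor of $[d]\times\rho_{(d)}$ has order $n-2$ on $2n-5$ names. By Lemma~\ref{lem:rem}(a), the class of $([d]\times\rho_{(d)})^c$ is $\rho(d)J_d$, where $J_d$ is the class obtained from any second factor of mass $1$. By Lemma~\ref{lem:base}, such a factor can avoid any given name $d'$ as well. Lemma~\ref{lem:rem}(a), applied to the first factor, then gives $J_d=J_{d'}$. Since $\sum_d\rho(d)=0$, we get $\pi^c\approx0$.
\end{proof}

We use the following facts on Specht modules from~\cite{Jam}. Over $\Z$, a Specht module is a direct summand, as an abelian group, of its permutation module. It is presented by its polytabloids subject to the alternating relations within columns and to the Garnir relations, each of which involves two columns only.

For a set $N$ of $2k-2$ names, let $S(N)$ be the span of the functions
$$A\longmapsto\prod_{l=1}^{k-1}\big(1_A(d_l)-1_A(d'_l)\big)$$
on the subsets $A\subseteq N$ of size $k-1$, where the pairs $\{d_l,d'_l\}$ partition $N$. This is the Specht module of shape $(k-1,k-1)$. For a rim $\theta$ on $k$ processes with names in $N$, let $\chi_i=1_A(w_i)$ and
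$$\xi(\theta)(A)=\int\Big(\prod_i\chi_i-\prod_i(\chi_i-1)\Big)\,d\theta.$$
This makes sense because every monomial of the integrand misses a process. It vanishes if $\theta$ is fillable, since $k$ distinct names fit neither in $A$ nor in $N\setminus A$.

For a rim $\theta$ on $[n]$ with names in $C$, restricting to $w_j=c$ gives a rim on $[n]\setminus\{j\}$ with names in $C\setminus\{c\}$. Applying $\xi$ to it, for all $c$, gives a function $\xi_j(\theta)$ of the pair $(c,A)$. Let $L=\bigoplus_cS(C\setminus\{c\})$. Inside $L$ lies the Specht module $H$ of shape $(n-2,n-2,1)$, where $c$ is the entry of the last row.

\begin{lemma}\label{lem:rim}
For a rim on $k$ processes with names in $N$, we have $\xi(\theta)\in S(N)$, and $\xi(\theta)=0$ implies that $\theta$ is fillable. For rims on $[n]$ with names in $C$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\xi_j(\theta)=0$ for all $j$, then $\theta$ is fillable.
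\item If $\xi_2(\theta)\in H$, then $\sum_j\xi_j(\theta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of an oriented simplex on $l+1$ names, viewed as an alternating function of $l$ names, is a harmonic measure. We call it {\em elementary}. It is a pair for $l=1$, and we call it a {\em hexagon} for $l=2$. Shareshian and Wachs~\cite[Section 6]{SW} proved that the harmonic measures, that is, the top cycles of a chessboard complex, are generated by products of elementary measures on disjoint sets of processes and names.

Identify a harmonic measure $z$ on all processes but the first with the rim $(z,0,\ldots,0)$. This rim is fillable if $z$ omits a name, since we can give that name to the first process. An alternating harmonic measure is a cycle in the simplex on the names, and so is a sum of elementary ones. Hence:
\begin{itemize}
\item[$(*)$] A product is fillable if it has an alternating harmonic factor on two processes and four names, or on three processes and five names.
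\end{itemize}

Let $\theta$ be a rim on $k$ processes with $2k-2$ names. The case $k=1$ is trivial. Otherwise, all restrictions of $\theta$ to $w_1=d$ are fillable by~\eqref{eq:conn}. Subtracting the marginals of the sum of their fillings leaves a rim $(z,0,\ldots,0)$. Modulo fillable rims, $z$ is a combination of products that use all names, that is, of products of pairs. The map $\xi$ sends these to the polytabloids. A Garnir combination of products of two pairs is an alternating measure. By $(*)$, the Garnir relations therefore hold modulo fillable rims. This proves the first assertion.

Now let $\theta$ be a rim on $[n]$ with $\xi_1(\theta)=0$. By the first assertion, the same reduction applies. This time, the products that use all names consist of one hexagon and of pairs. If the hexagon is on the processes $j<k$, then $\xi_j=-\xi_k$ is the polytabloid in $H$ whose columns are the hexagon and the pairs, and all other $\xi_l$ vanish. Thus $\sum_j\xi_j$ vanishes on $\ker\xi_1$, and by symmetry on $\ker\xi_2$. Moreover, $\xi_2(\ker\xi_1)=H$. This proves (b).

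For (a), call the {\em profile} of a measure on three processes the list of its three symmetrizations in two of the processes. A measure with zero profile is alternating. For a hexagon on $j<k$ times a pair on $l$, the symmetrizations that leave out $j$, $k$, and $l$ are the polytabloid of shape $(2,2,1)$, its negative, and zero. By $(*)$, we can therefore replace a hexagon on $j,k$, where $2<j<k$, by the difference of the same hexagon on $2,k$ and on $2,j$. So $\theta$ is equivalent to $\sum_{k\geq3}\theta^k$, where $\theta^k$ is a combination of products with their hexagon on $2,k$. Again by $(*)$, these products satisfy the Garnir relations modulo fillable rims. Since $\xi_k(\theta^k)=\xi_k(\theta)=0$, each $\theta^k$ is fillable.
\end{proof}

The last lemma is a known tool in homological stability; see~\cite[Theorem 2.4]{GRW}. We include the proof because we need linear subdivisions. A simplicial map is {\em nondegenerate} if it is injective on every simplex.

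\begin{lemma}\label{lem:fill}
Let $\K$ be a simplicial complex in which the link of each simplex $\sigma$, including the empty one, is $(d-|\sigma|-1)$-connected. Let $D$ be a triangulated PL $d$-ball. Every nondegenerate map $\partial D\to\K$ extends to a nondegenerate map on a subdivision of $D$ that leaves $\partial D$ unchanged.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. Relative simplicial approximation gives a simplicial extension $g$. Call a nonempty simplex {\em bad} if each of its vertices has the same image as another of its vertices. Let $\beta$ be a bad simplex of maximal dimension $k\geq1$. It is not in $\partial D$, so its link $S$ is a $(d-k-1)$-sphere. By maximality, $g$ maps $S$ nondegenerately into the link of $g(\beta)$. Since $|g(\beta)|\leq k$, induction extends this map nondegenerately to a subdivision $D'$ of the cone over $S$ from the barycenter of $\beta$. Replacing $\beta*S$ by $\partial\beta*D'$ removes $\beta$ and creates no new bad simplex.
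\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:law}]
Anchored laws form a group. It is thus enough to find, for each prime $p$, an anchored law whose mass is prime to $p$. Write the base $p$ expansion of $n$ as a sum $a_1+\cdots+a_s$ of powers of $p$, with $a_1\leq\cdots\leq a_s$. By~\ref{i} and~\ref{ii}, either $s\geq3$, or $p$ is odd and $n=2a$ for a power $a\geq p$ of $p$.

\smallskip\noindent{\em Case 1: $s\geq3$.}
Choose disjoint sets $N_i\subseteq C$ with $|N_i|\geq2a_i-1$, and names $c_i\in N_i$ with $c_1=c_0$. Let $\mu_i$ be a law of order $a_i$ on $N_i$ whose restriction to the words of length one is $1_{c_i}$. The product $\mu$ of the $\mu_i$ has mass prime to $p$.

For $c\in N_i$, the law $(\mu_c)_+$ is obtained from this product by replacing $\mu_i$ with a law of order $a_i-1$ and mass $\mu_i(c)$. By Lemma~\ref{lem:rem}, the pointed law $\mu_c$ is removable unless $c$ is one of the $c_i$.

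Fix $i\geq2$. We have $a_i\geq2$ or $s\geq4$, since otherwise $n-2$ would be a power of $p$. So Lemma~\ref{lem:rem}(b) applies, and the class of $\mu_{c_i}$ does not depend on the sets of names. For the same reason, there are enough names for a new choice of the sets in which the $i$th set contains both $c_0$ and $c_i$. With this choice, form two products as above that differ only in the $i$th factor. Let the restriction of this factor to the words of length one be $1_{c_0}$ in the first product and $1_{c_i}$ in the second.

The difference $\delta_i$ of the two products has mass $0$. By Lemma~\ref{lem:rem}, we have $(\delta_i)_{c_i}\approx-\mu_{c_i}$, and $(\delta_i)_c\approx0$ for $c\notin\{c_0,c_i\}$. Hence $\mu+\sum_{i\geq2}\delta_i$ is anchored.

\smallskip\noindent{\em Case 2: $p$ is odd and $n=2a$.}
An anchored law, together with the local laws that witness it, is a solution of a homogeneous linear system over $\Z$. It is therefore enough to find one of mass $1$ over the $p$-adic integers $\Z_p$, and we extend all scalars to $\Z_p$.

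For $U\subseteq C$, let $e_U\in\Z_p[\Sym_U]$ be a primitive idempotent that acts as $1$ on the trivial module, and let $e=e_C$. A finitely generated module $P$ satisfies $e_UP=0$ if and only if $P/pP$ has no trivial composition factor. By James' theorem~\cite[Theorem 24.15]{Jam}, the Specht module of shape $(u-j,j)$ has such a factor only if every nonzero base $p$ digit of $j$ equals the corresponding digit of $u+1$.

By the branching rule, $L/H$ is a lattice with the character of shape $(n-1,n-2)$. The digits of $2a-2$ and $4a-2$ in the position of $a$ are different, so
\begin{equation}\label{eq:eL}
eL\subseteq H.
\end{equation}

A law $\theta$ of order $n-1$ on $C$ defines the rim $(\theta,\ldots,\theta)$, and it extends to a law of order $n$ if this rim is fillable. We regard $\Xi(\theta)=(\xi_1(\theta),\ldots,\xi_n(\theta))$ as an element of $L\otimes\Z_p^n$. We pair a vector $v\in\Z_p^n$ with a form $Q=\sum_jq_jX^{j-1}Y^{n-j}$ by $\sum_jq_jv_j$.

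Fix $(c,A)$, and let $E$ be the linear functional that sends $X^kY^l$ to the sum of the $\theta(ucv)$ with $u\in A^k$ and $v\in A^l$. By~\eqref{eq:law},
$$\sum_jq_j\,\xi_j(\theta)(c,A)=E\big(Q(X,Y)-Q(X-1,Y-1)\big).$$
So $\Xi(\theta)$ is always orthogonal to $(X-Y)^{n-1}$. Let $\Lambda\subseteq\Z_p^n$ be the orthogonal complement of the two forms $(X-Y)^{n-1}$ and $(X^n-Y^n)/(X-Y)$. These are independent modulo $p$, because $(X^a-Y^a)^2$ and $X^{2a}-Y^{2a}$ are. By~\eqref{eq:eL} and Lemma~\ref{lem:rim}(b), we have $\Xi(e\theta)\in eL\otimes\Lambda$.

\begin{claim}
Every element of $eL\otimes\Lambda$ equals $\Xi(\theta_0)$ for some law $\theta_0$ of order $n-1$ and mass $0$.
\end{claim}

\begin{proof}
Let $b$ be a power of $p$ with $1\leq b<a$. Take a law $\rho$ of order $b-1$ and mass $1$ on a set $N$ of $2b-2$ names, and view it as a rim on $b$ processes. Since $Y^b-(Y-1)^b\equiv1$, the function $\xi(\rho)$ is constantly $1$ modulo $p$. On the names in $C\setminus N$, take a measure $z$ on $[n-b]$ that is the product of pairs and of one hexagon, the latter in positions $j<k$.

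The law $z*\rho$ has mass $0$. Its rim is a sum over the sets $F=\{f_1<\cdots<f_{n-b}\}\subseteq[n]$ of positions occupied by $z$. Thus $\Xi(z*\rho)=y\otimes v$, where $y\in H$ is the product of $\xi(\rho)$ with the polytabloid of $z$, and $v=\sum_F(1_{f_j}-1_{f_k})$. The vector $v$ lies in $\Lambda$. Let $H_b$ be the span of all such $y$, and let $\Lambda_b$ be the span of all such $v$. It is enough to prove that $eH\subseteq H_b$ for each $b$, and that $\sum_b\Lambda_b=\Lambda$.

Let $U\subseteq C$ have size $b-1$. By James' theorem, $e_U$ acts on functions of subsets by averaging over $\Sym_U$. Apply it to a polytabloid in $H$ whose column of length three avoids $U$. If $U$ contains one of the other columns, the result is zero. Otherwise, the $b-1$ pairs that meet $U$ cover a set $N$, and their product is replaced by an element of $S(N)$. Up to a global sign, its value at $A$ is $(-1)^i/\binom{b-1}{i}$, where $i=|A\cap U|$. This value is $1$ modulo $p$, so the element is congruent to $\xi(\rho)$ modulo $pS(N)$. In both cases the result lies in $H_b+pH$.

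Choose four disjoint sets $U$. Their idempotents commute, and every column of length three avoids one of the sets. The product of the four idempotents thus annihilates $H/(H_b+pH)$, while it acts as $1$ on the trivial module. Hence $eH\subseteq H_b$.

It remains to consider the $\Lambda_b$. Let $\partial_bQ$ be the coefficient of $T^b$ in $Q(X+T,Y+T)$. The pairing of $Q$ with $\sum_F1_{f_j}$ is the $j$th coefficient of $\partial_bQ$. Let $Q$ be a form over $\F_p$ that is orthogonal to all $\Lambda_b$. Then all coefficients of $\partial_bQ$ are equal, and $P=(X-Y)Q$ satisfies
$$\partial_bP=\gamma_b\,(X^{n-b}-Y^{n-b})$$
for some scalar $\gamma_b$. We have $\partial_b^{\,p}=0$, whereas
$$\partial_b^{\,p-1}(X^{n-b}-Y^{n-b})=(p-1)!\,(X^{n-pb}-Y^{n-pb})\neq0.$$
So $\gamma_b=0$ for all $b$, and $P$ is a polynomial in $X-Y$ and $Y^a$. It therefore lies in the span of $(X-Y)^{2a}$ and $(X-Y)^aY^a$. Thus the reduction of $\sum_b\Lambda_b$ modulo $p$ has dimension at least $n-2$, and $\sum_b\Lambda_b=\Lambda$ by Nakayama's lemma.
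\end{proof}

Take any law $\theta$ of order $n-1$ and mass $1$ on $C$. The claim provides $\theta_0$ of mass $0$ with $\Xi(e\theta-\theta_0)=0$. By Lemma~\ref{lem:rim}(a), the law $e\theta-\theta_0$ extends to a law $\mu$ of order $n$ and mass $1$.

The base $p$ digits of $n-1=2a-1$ have sum at least $3$. A product thus gives a $\Z_p$-valued law $\rho$ of order $n-1$ and mass $1$ on any $2n-5$ names. By adding to $\mu$ multiples of the laws $(1_{c_0}-1_c)*\rho$, we arrange that $\mu(c)=0$ for all $c\neq c_0$. Since $n-1$ is a unit in $\Z_p$, Lemma~\ref{lem:zero} shows that $\mu$ is then anchored.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Write $\Ch_F$ for $\Ch(F,C)$. We first build a continuous map $f\colon\Delta\to\Ch_{[n]}$ that sends each $\Delta^F$ into $\Ch_F$ and commutes with the increasing bijections between faces. A point $x$ is {\em singular} if $f(x)$ is a vertex. We shall make $f$ {\em conical}, in the following sense. There are finitely many singular points. For some small $\eps>0$, the neighborhood $B_x=x+\eps(\Delta-x)$ of each of them is mapped into the open star of $f(x)$, affinely along each ray from $x$. We may decrease $\eps$ at any time, so the $B_x$ can be assumed disjoint. Let $S_x$ be the frontier of $B_x$ in $\Delta$.

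Let $x\in\Delta^F$ be singular, and let $w$ be a top simplex of $\Ch_F$ containing $f(x)$. Orient $\Delta^F$ and $w$ by the order of $F$. The {\em local degree} $d(x,w)$ is the degree of $f$ on $B_x\cap\Delta^F$ over the interior points of $w$ close to $f(x)$. These numbers describe the chain that $S_x\cap\Delta^F$ traces in the link of $f(x)$. View $w$ as a word, with the positions in $\supp(x)$ marked and with $f(x)$ as its pivot. We say that $x$ {\em follows} a local law $\eta$ if $d(x,w)=\eta(w)$ for all $F$ and $w$.

We define $f$ on $\Delta^{[t]}$ for $t=1,\ldots,n$ in turn, which determines it on all faces with $t$ vertices. For $t<n$, each new singular point is given a local law, which it and its copies will follow from then on.

\smallskip\noindent{\em Faces with one or two vertices.}
Let $\mu$ be an anchored law of mass $1$, and fix a name $d\neq c_0$. By Lemma~\ref{lem:base}, there is a pointed law $\eta_0\approx\mu_{c_0}$ with $\eta_0(c_0a)=\eta_0(ac_0)=1_d(a)$ for all $a$. We send the point $\Delta^{[1]}$ to $(1,c_0)$ and give it the law $\eta_0$. Choose local laws $\eta_{j,c}$ of type $(2,j,c)$ such that $\mu_c$ is the sum of the shadows of $\eta_{1,c}$ and $\eta_{2,c}$, plus $\eta_0$ when $c=c_0$.

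The values of $\mu$ on the words of length two form a $1$-chain in the connected graph $\Ch_{[2]}$, with boundary $(2,c_0)-(1,c_0)$. Let $f$ map $\Delta^{[2]}$ onto a walk from $(1,c_0)$ to $(2,c_0)$ with this chain. By inserting backtracks, we make the walk start with the edge $c_0d$, end with the edge $dc_0$, and pass through every vertex in between.

The local degrees at an interior singular point form a harmonic measure, and we give this point the local law provided by Lemma~\ref{lem:base}. The bases of the interior points above $(j,c)$ add up to the base of $\eta_{j,c}$. We can thus change the law of one of them, without changing its base, so that their laws add up to $\eta_{j,c}$. The laws of the points added at $t=3$ will add up to zero for each type. Consequently, for $t\geq3$, for every top simplex $w$ of $\Ch_{[t]}$, and for every vertex $v$ of $w$, the prescribed local degrees satisfy
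\begin{equation}\label{eq:deg}
\sum_{x\in\partial\Delta^{[t]},\ f(x)=v}d(x,w)=\mu(w).
\end{equation}

\smallskip\noindent{\em Faces with $t\geq3$ vertices.}
The map $f$ is already defined on $\partial\Delta^{[t]}$. Write $\Ch=\Ch_{[t]}$, and let $L_v$ be the link in $\Ch$ of a vertex $v$. By~\eqref{eq:conn}, if $t<n$, then $\Ch$ is $(t-2)$-connected and $L_v$ is $(t-3)$-connected. If $t=n$, both connectivities are lower by one.

Let $x\in\partial\Delta^{[t]}$ be singular, with $f(x)=v$. The set $S_x\cap\Delta^{[t]}$ is a $(t-2)$-ball. Its boundary is already mapped into the punctured open star of $v$, which is homotopy equivalent to $L_v$. The rules of a local law say precisely that the chain prescribed for this ball has the given boundary. By the Hurewicz theorem, $\pi_{t-3}(L_v)\to\widetilde H_{t-3}(L_v)$ is injective and $\pi_{t-2}(L_v)\to H_{t-2}(L_v)$ is surjective. So $f$ extends to the ball with the prescribed chain. We then extend it along rays to $B_x\cap\Delta^{[t]}$.

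What remains of $\Delta^{[t]}$ is a $(t-1)$-ball $D$. Its boundary is mapped into the complement $E$ of the vertices in $\Ch$.

\begin{claim}
The map $\partial D\to E$ is null-homologous.
\end{claim}

\begin{proof}
Let $E'$ be the part of $E$ in the $(t-2)$-skeleton of $\Ch$. It deformation retracts onto a complex of dimension $t-3$. Hence $H_{t-2}(E)$ injects into $H_{t-2}(E,E')$, which is a direct sum over the top simplices $w$. Each vertex $v$ of $w$ defines an element of the summand of $w$, namely a small $(t-2)$-simplex cutting off $v$, and these $t$ elements sum to zero. In the class of $\partial D$, the coefficient of the element at $v$ is, up to a global sign, the left-hand side of~\eqref{eq:deg}. It does not depend on $v$, so the class vanishes.
\end{proof}

Suppose that $t=3$. Since $\Ch$ is simply connected, $f$ extends to $D$. By the claim, the class of the extension in $H_2(\Ch,E)=\bigoplus_vH_1(L_v)$ comes from $H_2(\Ch)=\pi_2(\Ch)$. We modify the extension so that this class is zero. Up to homotopy, $\Ch$ is obtained from $E$ by attaching cones over loops in the $L_v$. We can therefore deform the extension, relative to $\partial D$, into a conical one. Give the new singular points the local laws provided by Lemma~\ref{lem:base}. Their bases add up to zero above each vertex, and by additivity so do their laws, as promised.

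Suppose that $4\leq t<n$. By van Kampen's theorem and the homology sequence of $(\Ch,E)$, the space $E$ is $(t-3)$-connected. By the claim and the Hurewicz theorem, $f$ extends to a map $D\to E$. There is no new singular point.

Suppose finally that $t=n$. Since $\Ch$ is $(n-3)$-connected, the claim shows that $f$ extends to a map $D\to\Ch$. Here $E$ and the $L_v$ are $(n-4)$-connected, and $(\Ch,E)$ is $(n-3)$-connected. As $n-1\leq2n-7$, homotopy excision~\cite[Proposition 4.28]{Hat} gives
$$\pi_{n-1}(\Ch,E)\cong\pi_{n-1}\Big(\bigvee_v\Sigma L_v\Big)\cong\bigoplus_v\pi_{n-2}(L_v).$$
Every element of this group is thus a sum of cones over spheres in the links. So the extension can again be made conical.

\smallskip\noindent{\em From the map to a naming.}
Outside the interiors of the $B_x$, the map $f$ avoids the vertices. Triangulate this compact region so that the increasing bijections between faces are simplicial and each simplex $\rho$ is mapped into the open star of some edge. To do so, cut it by the hyperplanes $y_i=\gamma$, for all $i$ and all constants $\gamma$ occurring in the equations of the $B_x$, and take iterated barycentric subdivisions.

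Let $\sigma(\rho)$ be the simplex formed by the vertices of $\Ch_{[n]}$ whose barycentric coordinate is positive on all of $f(\rho)$. It has at least two vertices. Let $\Gamma(\rho)$ be its closed star in $\Ch_F$, where $\Delta^F$ is the smallest face containing $\rho$. Now triangulate each $B_x$ as the cone from $x$ over $S_x$, and put $\Gamma(x*\rho)=\Gamma(\rho)$ and $\Gamma(x)=\{f(x)\}$. Since $f(x)\in\sigma(\rho)$ for $\rho\subseteq S_x$, we have $\Gamma(\rho')\subseteq\Gamma(\rho)$ whenever $\rho'$ is a face of $\rho$.

Unless $\rho$ is a singular point, the link of a simplex $\tau$ in $\Gamma(\rho)$ is either a cone, or a chessboard complex with $k=|F|-|\tau|$ rows and $2n-3-|\tau|$ columns, where $|\tau|\geq2$. In the second case there are at least $2k-1$ columns, so the link is $(k-2)$-connected. Lemma~\ref{lem:fill} therefore applies to $\Gamma(\rho)$ with $d=\dim\rho\leq|F|-1$.

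By induction on the dimension, we subdivide each $\rho$ and map it nondegenerately into $\Gamma(\rho)$. We make the same choices for simplices that correspond under increasing bijections. The image $(i,c)$ of a vertex gives its owner $i$ and its name $c$, and this is a proper nice naming.
\end{proof}

\begin{remark}
Faces with two and three vertices are the only proper faces in whose interior we had to place singular points, apart from the corners. For larger proper faces, the Hurewicz theorem made this unnecessary. This explains why $n-2$ and $n-3$ occur in condition~\ref{i} and $n-4$ does not.
\end{remark}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
By the computability theorem, a protocol with $2n-3$ names exists exactly when there is a proper nice naming with $2n-3$ names. Proposition~\ref{prop:nec} shows that~\ref{i} and~\ref{ii} are necessary. If they hold, then $n\geq6$, Proposition~\ref{prop:law} gives an anchored law of mass $1$, and Proposition~\ref{prop:real} gives the naming.
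\end{proof}

\begin{proof}[Proof of Theorem~\ref{log}]
The first inequality follows from Proposition~\ref{prop:log} and the computability theorem. The second holds because $n\geq2^{\alpha(n)}-1$.
\end{proof}

\begin{remark}
We always have $M(n+1)\geq M(n)+1$. As in~\cite{ACHP}, let the process with the smallest identifier run alone until it has a name; the other processes then solve renaming without that name. Since $M(56)=110$, Theorem~\ref{main} gives $M(57)=111$. The first value that our results leave open is $M(58)$, which is $112$ or $113$.
\end{remark}

\end{document}
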